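\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}

\title[Hybrid sup-norm bounds for division algebras]{Hybrid sup-norm bounds of Iwaniec--Sarnak strength for division algebras}
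\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cO$ be an order of covolume $V$ in a central division algebra of prime degree $p\geq 3$ over $\Q$. We prove that an $L^2$-normalised Hecke--Maa{\ss} form of eigenvalue $\lambda$ on the associated compact space is $O(\lambda^{p(p-1)/8-\delta_1+\eps}V^{-\delta_2+\eps})$, where $\delta_1=\frac{p(p-1)}{16(2p-1)}$ and $\delta_2=\frac1{640p}$. The savings in Toma's hybrid bound are of size $p^{-3}$ and $p^{-4}$. For $V\leq\lambda^{p(p-1)/72}$ we reach $\delta_2=\frac1{4p-2}$, which gives the analogue of the bound $\lambda^{5/24}V^{-1/6}$ in degree two. We also save $V^{1/(64n)}$ for arbitrary orders in every degree $n\geq3$, prime or not.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and earlier work}

The sup-norm of an eigenfunction measures how much of its mass can gather at one point. Let $\phi$ be an $L^2$-normalised joint eigenfunction of the invariant differential operators on a fixed compact quotient of $\h^n=\SL_n(\R)/\SO(n)$, with large Laplace eigenvalue $\lambda$. Sarnak \cite{Sar} showed that
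\[
\|\phi\|_\infty\ll\lambda^{n(n-1)/8}.
\]
When the quotient is arithmetic and $\phi$ is also a Hecke eigenfunction, one expects to save a power of $\lambda$. One also expects to save a power of the volume $V$ as the quotient varies. A \emph{hybrid} bound does both at once.

For $n=2$, Iwaniec and Sarnak \cite{IS} lowered the exponent $1/4$ to $5/24$. For $\Gamma_0(q)$ with $q$ squarefree, Harcos and Templier \cite{HT} saved $V^{1/6}$, and Templier \cite{Tem15} combined the two results in the bound
\begin{equation}\label{eq-rank-one}
\|\phi\|_\infty\ll\lambda^{5/24+\eps}V^{-1/6+\eps}.
\end{equation}
Compact surfaces of large level were treated in \cite{Tem10,Sah}. Khayutin, Nelson and Steiner \cite{KNS} later saved $V^{1/4}$ for squarefree level by means of theta functions.

In higher rank, power savings in $\lambda$ were proved in \cite{BP,HNRR,BM,Mar14}, and recently for non-spherical forms in \cite{BHMM}. Gillman \cite{Gil} made the saving of Blomer and Maga explicit; it decays faster than exponentially in $n$. Less is known in the volume aspect. Hu \cite{Hu} treated minimal vectors of large depth. For $\Gamma_0(q)\subset\SL_n(\Z)$ with $n$ and $q$ prime, where $V\asymp q^{n-1}$, Toma \cite{Tom24} saved $q^{1/(4n^2)}$ away from the cusps.

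The closest work to ours is Toma's paper \cite{Tom23}. For locally norm-maximal orders in a division algebra of prime degree $p\geq3$, its main theorem is the bound \eqref{eq-main} below with
\begin{equation}\label{eq-toma}
\delta_1=\frac1{16p^3},\qquad \delta_2=\frac1{8p^3(p-1)}.
\end{equation}
In composite odd degree it covers orders of $\Gamma_0$-type, without uniformity in the algebra. General orders in composite degree are left open there.

\subsection{The main results and methods}

Let $A$ be a central division algebra of degree $n\geq3$ over $\Q$ that splits over $\R$. Let $\cO\subset A$ be any order and put $V=\vol(\cO^1\backslash\h^n)$. We consider Hecke--Maa{\ss} forms on the adelic quotient $X_\cO$ defined in Section \ref{sec-orders}. If $\cO$ is locally norm-maximal, then $X_\cO$ is just $\cO^1\backslash\h^n$. Norms are taken with respect to the Riemannian measure. We assume $\lambda\geq1$; otherwise $\lambda$ should be replaced by $1$.

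\begin{theorem}\label{thm-main}
Suppose that $A$ has prime degree $p\geq3$. Every $L^2$-normalised Hecke--Maa{\ss} form $\phi$ on $X_\cO$ with eigenvalue $\lambda$ satisfies
\begin{equation}\label{eq-main}
\|\phi\|_\infty\ll_{p,\eps}\lambda^{\frac{p(p-1)}8-\delta_1+\eps}\,V^{-\delta_2+\eps}
\end{equation}
with
\[
\delta_1=\frac{p(p-1)}{16(2p-1)},\qquad\delta_2=\frac1{640p}.
\]
If $V\leq\lambda^{p(p-1)/72}$, then \eqref{eq-main} holds with the same $\delta_1$ and with $\delta_2=1/(4p-2)$.
\end{theorem}

Thus $\delta_1$ grows linearly with the degree, and $\delta_2$ has size $p^{-1}$. Putting $p=2$ in the last pair of exponents gives exactly \eqref{eq-rank-one}. In the volume aspect the degree need not be prime.

\begin{theorem}\label{thm-vol}
Let $n\geq3$ be arbitrary. Every $L^2$-normalised Hecke--Maa{\ss} form $\phi$ on $X_\cO$ with eigenvalue $\lambda$ satisfies
\[
\|\phi\|_\infty\ll_{n,\eps}\lambda^{\frac{n(n-1)}8}\,V^{-\frac1{64n}+\eps}.
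\]
\end{theorem}

Both theorems are uniform in the algebra. For $p\geq5$, Theorem \ref{thm-main} improves both exponents in \eqref{eq-toma}. For $p=3$, the geometric mean of the two theorems does so: it gives $(3/80,1/384)$ in place of $(1/432,1/432)$. One would like to have $\delta_2=1/(4p-2)$ in Theorem \ref{thm-main} for all $V$, and the same result in composite degree. We do not prove this; see Section \ref{sec-remarks}.

We use an amplified pretrace formula, with the relation between two Hecke operators that underlies the amplifier of \cite{IS}. The geometric side is a sum over elements of $A$ of small \emph{denominator}. Since non-zero elements of $A$ have non-zero norm, these elements are well spaced, like Farey fractions. The arguments of \cite{SV,Tom23} require them all to lie in a proper subalgebra, which forces the amplifier to be short. We allow them to generate $A$.

In the discriminant aspect, we show that the elements lie in boundedly many subalgebras and varieties of dimension at most $n^2/2-n$. There are two cases, according to the successive minima of $\cO$. If the minima are large from early on, we use the determinant method of Bombieri--Pila and Heath-Brown \cite{BoP,HB}, with an $l$-adic gain in the spirit of Coppersmith \cite{Cop}. The size of this gain is governed by a last passage percolation constant. If the minima are far apart, then each element nearly preserves a subspace of $A$. We then apply a linear form of the isoperimetric method of Olson and Hamidoune (cf.\ \cite{EL,BSZ}).

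In the spectral aspect, we need decay of the spherical function along every root. For regular parameters this is due to Marshall \cite{Mar16}. We prove a version for all parameters from a first order differential system, a technique used for the Dunkl kernel in \cite{dJR,Lan}. Most elements are then counted with the spectral gap of the Hecke operators, as in the equidistribution of Hecke points \cite{COU}. Spectral counting also appears in \cite{BHMM}. The most singular elements are counted by spacing. Here we use Toma's observation that a difference of two rotations is singular in odd degree.

\subsection*{Notation}
Implied constants depend only on $n$ and $\eps$, and $\eps>0$ may change from line to line. The letter $l$ denotes a prime. We put $G=\SL_n(\R)$, $K=\SO(n)$ and
\[
N=\dim K=\tfrac12n(n-1),\qquad d=\dim\h^n=N(1+2/n).
\]
Dimensions of subspaces of $A$ are taken over $\Q$.

\section{Division algebras and Hecke operators}\label{sec-orders}

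Let $D$ be the absolute value of the discriminant of $\cO$ with respect to the reduced trace. By \cite[Proposition 2.1]{Tom23},
\begin{equation}\label{eq-volume}
V=D^{1/2+o(1)}.
\end{equation}
Write $A_+^\times$ for the elements of positive reduced norm, $\hat\cO=\cO\otimes\hat\Z$ and $\hat A=A\otimes\hat\Z$. We put
\[
X_\cO=A_+^\times\backslash\bigl(\h^n\times\hat A^\times/\hat\cO^\times\bigr).
\]
By strong approximation, the components of $X_\cO$ are indexed by $\hat\Z^\times/\nr(\hat\cO^\times)$. The order is called locally norm-maximal if this group is trivial. A Hecke--Maa{\ss} form is a joint eigenfunction of the invariant differential operators and the Hecke operators at all $l\nmid D$.

Translation by $g\in\hat A^\times$ replaces $\cO$ by the order $A\cap g\hat\cO g^{-1}$, which has the same discriminant. It therefore suffices to bound $\phi$ on the component $\cO^1\backslash\h^n$. We fix a point $z\in G$ and let $\|x\|_z$ be the Frobenius norm of $z^{-1}xz$, for $x\in A\subset M_n(\R)$. All estimates are uniform in $z$.

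\subsection{Denominators}

For $l\nmid D$ we identify $\cO_l$ with $M_n(\Z_l)$ and put $\Lambda_l=\Z_l^n$. Call $\gamma\in A^\times$ \emph{admissible} if $\gamma\in\cO_l^\times$ for all $l\mid D$. Its denominator is
\[
\den\gamma=\prod_{l\nmid D}[\Lambda_l+\gamma\Lambda_l:\Lambda_l].
\]
Then $|\nr\gamma|=\den\gamma^{-1}/\den\gamma$.

\begin{lemma}\label{lem-den}
Let $\gamma\neq\gamma'$ be admissible, with denominators $m$ and $m'$.
\begin{enumerate}
\item[(a)] For $l\nmid D$, all minors of $\gamma\in M_n(\Q_l)$ lie in $m^{-1}\Z_l$. In particular $m\gamma\in\cO$.
\item[(b)] We have $[\cO+\gamma\cO:\cO]=m^n$.
\item[(c)] We have $|\nr(\gamma-\gamma')|\geq(mm')^{-1}$, and hence $\|\gamma-\gamma'\|_z\geq(mm')^{-1/n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the Smith normal form. The determinant of $\gamma-\gamma'$ is a signed sum of products of a minor of $\gamma$ and a minor of $\gamma'$. So $mm'\nr(\gamma-\gamma')$ is integral at $l\nmid D$. It is also integral at $l\mid D$, and it is non-zero because $A$ is a division algebra.
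\end{proof}

For $\gamma\in A_+^\times$ let $\gamma_z=z^{-1}\gamma z/(\nr\gamma)^{1/n}\in G$. Let $\Omega\subset G$ be a large compact bi-$K$-invariant set depending only on $n$, and define
\[
A(m',m)=\{\gamma\in A_+^\times\text{ admissible}:\ \den\gamma^{-1}=m',\ \den\gamma=m,\ \gamma_z\in\Omega\}.
\]
By Lemma \ref{lem-den}(c), only $O(1)$ units $\gamma\in\cO^\times$ have $\|\gamma\|_z\ll1$. In particular $\#A(1,1)\ll1$.

\subsection{Hecke operators}

A Hecke operator acts by $\psi\mapsto\sum_{h\in\hat A^\times/\hat\cO^\times}\omega(h)\psi(\,\cdot\,h)$, and we call $\omega$ its kernel. At $l\nmid D$ the cosets correspond to the lattices $h\Lambda_l$.

Let $T_l$ be $l^{-(n-1)/2}$ times the sum over sublattices of index $l$. Call two lattices \emph{neighbours} if their intersection has index $l$ in each. Let $Y_l$ be $l^{1-n}$ times the sum over neighbours. Then
\begin{equation}\label{eq-hecke}
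T_lT_l^*=c_l+Y_l,\qquad c_l=1+l^{-1}+\dots+l^{1-n}.
\end{equation}
Let $\omega_{l,l'}\geq0$ be the kernel of $Y_lY_{l'}$. On $A_+^\times$ it is supported on admissible elements of norm $1$.

\begin{lemma}\label{lem-kernel}
For $l\neq l'$, the kernel $\omega_{l,l'}$ is supported on denominator $ll'$ and is at most $(ll')^{1-n}$. The kernel $\omega_{l,l}$ is supported on denominators $1$, $l$, $l^2$, where it is $O(1)$, $O(l^{1-n})$, $O(l^{4-2n})$, respectively.
\end{lemma}

\begin{proof}
The first claim is clear. The value $\omega_{l,l}(\gamma)$ is $l^{2-2n}$ times the number of common neighbours $\Lambda''$ of $\Lambda=\Lambda_l$ and $\Lambda'=\gamma\Lambda_l$. If $\Lambda=\Lambda'$, there are $O(l^{2n-2})$ of them. In all cases $\Lambda\cap\Lambda'\cap\Lambda''$ has index at most $l^2$ in $\Lambda$, which gives the claim on the support.

Suppose that $\den\gamma=l$. If $\Lambda\cap\Lambda''=\Lambda'\cap\Lambda''$, then $\Lambda''$ contains $\Lambda\cap\Lambda'$ with index $l$. Otherwise $\Lambda''$ is the sum of these two intersections, so it has index $l$ in $\Lambda+\Lambda'$. This leaves $O(l^{n-1})$ choices.

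Suppose that $\den\gamma=l^2$. Then $\Lambda\cap\Lambda''$ and $\Lambda'\cap\Lambda''$ are distinct, and both contain $\Lambda\cap\Lambda'$. There are at most $l+1$ choices for each, and $\Lambda''$ is their sum.
\end{proof}

Suppose that $n$ is prime. The Jacquet--Langlands correspondence \cite{Bad} transfers each automorphic representation of $A^\times$ to a discrete one of $\GL_n$, with the same components at the split places. By \cite{MW}, the latter is cuspidal or a character. In the cuspidal case its Satake parameters at $l\nmid D$ have modulus at most $l^\theta$, where $\theta=\frac12-\frac1{n^2+1}$, by \cite{LRS}. Hence
\begin{equation}\label{eq-gap}
\|T_l\|\ll l^\theta\quad\text{on the orthogonal complement of the locally constant functions.}
\end{equation}

\section{The amplified pretrace formula}\label{sec-amp}

Let $\mathfrak a$ be the space of real diagonal matrices of trace zero, identified with its dual. Products over $\alpha$ run over the positive roots $\alpha(H)=H_i-H_j$, $i<j$. We say that this root \emph{crosses} the indices $k$ with $i\leq k<j$. If $J$ of the indices $1,\dots,n-1$ are marked, then the number $R$ of roots crossing a marked index satisfies
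\begin{equation}\label{eq-cross}
R\geq N-\binom{n-J}2=\frac{J(2n-1-J)}2\geq\frac{Jn}2 .
\end{equation}

We normalise spectral parameters so that the tempered ones are real. For real $\nu$ put
\[
S(\nu)=\prod_\alpha(1+|\alpha(\nu)|),\qquad T(\nu)=1+\max_\alpha|\alpha(\nu)|,\qquad\tau(\nu)=T(\nu)\Bigl(\frac{S(\nu)}{T(\nu)^N}\Bigr)^{2/n}.
\]
Thus $\tau(\nu)\leq T(\nu)$, and the two are comparable away from the walls.

\subsection{Decay of spherical functions}

\begin{lemma}\label{lem-spherical}
For real $\nu$ and $H\in\mathfrak a$ with $\|H\|\ll1$, the spherical function satisfies
\[
\varphi_\nu(e^H)\ll\prod_\alpha\bigl(1+\tau(\nu)|\alpha(H)|\bigr)^{-1/2}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $H_1>\dots>H_n$. By \cite{Opd} (see also \cite{Sch}), there is an analytic function $F$ on $\mathfrak a$ with $F(0)=1$ and
\[
\partial_yF(x)+\sum_\alpha\alpha(y)\frac{F(x)-F(s_\alpha x)}{1-e^{-2\alpha(x)}}=\Bigl(i\nu(y)+\frac12\sum_\alpha\alpha(y)\Bigr)F(x),
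\]
and $\varphi_\nu(e^H)$ is the average of $F$ over the $n!$ permutations $y$ of $H$. For these $y$ put $F_y(t)=F(ty)$, and let $E(t)=\sum_y|F_y(t)|^2$. Join $y$ and $y'$ by an edge if they differ by a transposition. For $0<t\leq1$ we obtain
\begin{equation}\label{eq-ode}
F_y'=i\nu(y)F_y-\frac1{2t}\sum_{y'\sim y}(F_y-F_{y'})+O(E^{1/2}),
\end{equation}
and therefore
\[
E'=-\frac1t\sum_{\text{edges}}|F_y-F_{y'}|^2+O(E).
\]

The frequency of an edge is $\vartheta=\nu(y)-\nu(y')$. Call the edge \emph{active} at time $t$ if $t|\vartheta|\geq C$, where $C$ is large in terms of $n$. Let $v(t)$ be the least number of active edges at a vertex. The interval $(0,1]$ splits into $O(1)$ intervals on which the set of active edges is constant. On each of them put
\[
\tilde E=E-\sum_{\text{active}}2\operatorname{Re}\frac{F_y\overline{F_{y'}}}{i\vartheta t}=E\Bigl(1+O\Bigl(\sum_{\text{active}}\frac1{t|\vartheta|}\Bigr)\Bigr)\asymp E.
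\]
By \eqref{eq-ode} we have $(F_y\overline{F_{y'}})'=i\vartheta F_y\overline{F_{y'}}+O(E/t)$. We drop the inactive edges from $E'$. The cross terms of the active edges cancel in $\tilde E'$, and we get
\[
\tilde E'\leq\Bigl(-\frac{v(t)}t+O\Bigl(1+\sum_{\text{active}}\frac1{t^2|\vartheta|}\Bigr)\Bigr)\tilde E.
\]
The error term has bounded integral. Hence
\begin{equation}\label{eq-energy}
|\varphi_\nu(e^H)|^2\leq E(1)\ll\exp\Bigl(-\int_0^1v(t)\frac{dt}t\Bigr).
\end{equation}

It remains to bound this integral from below. Write $T=T(\nu)$ and $a_k=\log(T(H_k-H_{k+1}))$. Let $a_\alpha$ be the largest $a_k$ among the indices crossed by $\alpha$, so that $a_\alpha\leq\log(T\alpha(H))\leq a_\alpha+\log n$. Put
\[
b_\alpha=\log\frac T{1+|\alpha(\nu)|}\geq0,\qquad B=\sum_\alpha b_\alpha,
\]
so that $\tau(\nu)=Te^{-2B/n}$. Mark the indices $k$ with $a_k>2B/n$. Let $J$ be their number and let $\mathcal R$ be the set of roots crossing one of them.

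The edges at a given vertex have $|\vartheta|=\alpha(H)|\alpha'(\nu)|$ for some permutation $\alpha\mapsto\alpha'$ of the positive roots. Write $t=C'e^{-u}$ with a large constant $C'$. Since $H$ is bounded, the edge is active if $a_\alpha-b_{\alpha'}>u$. Therefore
\[
v(t)\geq\#\{\alpha\in\mathcal R:a_\alpha>u\}-\#\{(k,\alpha'):k\text{ marked},\ u<a_k\leq u+b_{\alpha'}\}.
\]
We integrate over $u>\log C'$ and use \eqref{eq-cross}:
\[
\int_0^1v(t)\frac{dt}t\geq\sum_{\alpha\in\mathcal R}a_\alpha-JB-O(1)\geq\sum_\alpha\max\Bigl(0,a_\alpha-\frac{2B}n\Bigr)-O(1).
\]
The last sum is $\sum_\alpha\log(1+\tau(\nu)\alpha(H))+O(1)$, so the lemma follows from \eqref{eq-energy}.
\end{proof}

\subsection{The test function and the amplifier}

Let $\mu$ be the spectral parameter of $\phi$. Its imaginary part is bounded. From now on $S$, $T$ and $\tau$ denote the values of the above functions at $\mu^*=\operatorname{Re}\mu$. We have $T\ll\lambda^{1/2}$ and $S\leq T^N$.

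Let $h$ be the Fourier transform of a fixed even, non-negative function in $C_c^\infty(\mathfrak a)$ of integral $1$. Then $h(\mu-\mu^*)\geq1$. By Newton's identities there is $1\leq j\leq n!$ such that the function $h_\mu(\nu)=\sum_{\sigma\in S_n}h(\sigma\nu-\mu^*)^j$ has $|h_\mu(\mu)|\gg1$. Let $f$ be the bi-$K$-invariant function with spherical transform
\[
\tilde f(\nu)=h_\mu(\nu)\overline{h_\mu(\bar\nu)}.
\]
For a unitary parameter, $\bar\nu$ is a permutation of $\nu$. Thus $\tilde f\geq0$ on the spectrum and $\tilde f(\mu)\gg1$. By the Paley--Wiener theorem \cite[Ch.~IV]{Hel}, $f$ is supported in a fixed set $\Omega$.

In the inversion formula, the Plancherel density is $O(S(\nu))$. Moving from $\mu^*$ to $\nu$ changes $S$ and $\tau$ by at most a fixed power of $2+\|\nu-\mu^*\|$. The rapid decay of $h$ and Lemma \ref{lem-spherical} therefore give
\[
f(g)\ll S\cdot w(g),\qquad w(k_1e^Hk_2):=\prod_\alpha(1+\tau|\alpha(H)|)^{-1/2}.
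\]

Let $Q$ be a Hecke operator with eigenvalue $Q(\phi)$ on $\phi$, and let $\omega$ be the kernel of $QQ^*$. All terms on the spectral side of the pretrace formula for $f$ and $\omega$ are non-negative, so
\[
|Q(\phi)|^2|\phi(z)|^2\ll\sum_{\gamma\in A_+^\times}|\omega(\gamma)f(\gamma_z)|.
\]
The choice $Q=1$ gives the baseline bound
\begin{equation}\label{eq-baseline}
|\phi(z)|^2\ll S.
\end{equation}

Now let $L\geq1$ and let $\cP$ be a set of primes in $[L,2L]$ not dividing $D$. If $|T_l(\phi)|\geq1/2$ for at least half of the $l\in\cP$, take $Q=\sum_lx_lT_l$, where $|x_l|=1$ and $x_lT_l(\phi)\geq0$. Otherwise take $Q=\sum Y_l$ over those $l\in\cP$ with $|T_l(\phi)|<1/2$. For these $l$ we have $Y_l(\phi)\leq-3/4$ by \eqref{eq-hecke}. In both cases $|Q(\phi)|\gg|\cP|$, and we conclude that
\begin{equation}\label{eq-pretrace}
|\cP|^2|\phi(z)|^2\ll S\cdot(L+\Sigma_1+\Sigma_2),
\end{equation}
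where
\[
\Sigma_1=L^{1-n}\sum_{l,l'\in\cP}\ \sum_{\gamma\in A(l,l')}w(\gamma_z),\qquad
\Sigma_2=\sum_{l,l'\in\cP}\ \sum_{\gamma_z\in\Omega}\omega_{l,l'}(\gamma)w(\gamma_z).
\]
Our task is to prove $\Sigma_1+\Sigma_2\ll L^{1+\eps}D^\eps$ for $L$ as large as possible.

\section{Counting in the discriminant aspect}\label{sec-disc}

In this section $n\geq3$ is arbitrary. Choose a reduced basis $b_1,\dots,b_{n^2}$ of $\cO$ with respect to $\|\cdot\|_z$, with lengths $\beta_1\leq\dots\leq\beta_{n^2}$. The lattice $\cO$ has covolume $D^{1/2}$. Writing $x=\sum x_ib_i$, reduction theory gives
\begin{equation}\label{eq-reduced}
1\leq\beta_1\ll1,\qquad\prod_i\beta_i\asymp D^{1/2},\qquad x_i\ll\|x\|_z/\beta_i .
\end{equation}
Put
\[
e=\lfloor n^2/2-n\rfloor+1.
\]
We call a subset of $A$ \emph{thin} if it lies in an algebraic subset of $A\otimes\mathbb C$ of dimension less than $e$ and total degree $O(1)$.

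Throughout the section, $\cS=A(m',m)$ with $m/2\leq m'\leq2m$. Its elements satisfy $\|\gamma\|_z\ll1$, and they are $m^{-2/n}$-separated by Lemma \ref{lem-den}(c). In a fixed ball, a real algebraic set of dimension $k$ and bounded degree contains $O(\sigma^{-k})$ points that are $\sigma$-separated, for $\sigma\leq1$. This follows from the tube estimate of \cite{Won}. Hence
\begin{equation}\label{eq-thin}
\text{a thin subset of $\cS$ has $O(m^{n-2})$ elements.}
\end{equation}

\subsection{The determinant method}

For a non-negative $n\times n$ matrix $a$, let $\Pi(a)$ be the largest sum of entries along a path from $(1,1)$ to $(n,n)$ with steps $(1,0)$ and $(0,1)$. If the entries are independent exponential random variables of mean $1$, then $\Pi(a)/n\to4$ as $n\to\infty$, by a theorem of Rost \cite{Ros}. Concatenating paths in diagonal blocks and using the law of large numbers, we deduce that
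\begin{equation}\label{eq-lpp}
\mathbb E\,\Pi(a)\leq4n\qquad\text{for every }n.
\end{equation}

\begin{lemma}\label{lem-det}
If $\beta_1\cdots\beta_e\geq m^{\min(e,4n)+\eps}$, then $\cS$ is thin.
\end{lemma}

\begin{proof}
We may assume that $m$ is large, since otherwise $\#\cS\ll1$. If $e\leq4n$, then $\beta_e\geq m^{1+\eps/e}$. As $m\cS\subset\cO$, it follows from \eqref{eq-reduced} that $\cS$ lies in the span of $b_1,\dots,b_{e-1}$.

Now let $e>4n$. Let $\mathcal Y$ be a $\Q$-irreducible subvariety of the affine space $A$, of dimension $k\geq e$ and bounded degree. We claim that some rational polynomial of bounded degree vanishes on $\cS\cap\mathcal Y$ but not on $\mathcal Y$. The lemma then follows from B\'ezout's theorem, by descending induction on the dimension.

Let $h(u)$ be the dimension of the space of polynomials of degree at most $u$ restricted to $\mathcal Y$. This is the Hilbert function of the projective closure. Only finitely many functions occur for reduced equidimensional varieties of bounded degree (a theorem of Kleiman; see \cite{Hoa}). The terms $o(1)$ below refer to $u\to\infty$ and are therefore uniform in $\mathcal Y$. Put
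\[
P=h(0)+\dots+h(u-1)=(1+o(1))\frac{uh(u)}{k+1}.
\]
Let $\mathcal B$ be the set of standard monomials for $\mathcal Y$ of degree at most $u$, in the coordinates $x_i$ and for a graded monomial order. Suppose that no non-trivial combination of them vanishes on $\cS\cap\mathcal Y$. Then there are $h(u)$ points $\gamma_j\in\cS\cap\mathcal Y$ with
\[
\Theta=\det\bigl(F(\gamma_j)\bigr)_{F\in\mathcal B,\,j}\in\Q^\times .
\]

\emph{The upper bound.} Let $P_i$ be the sum of the exponents of $x_i$ over $\mathcal B$. Divisors of standard monomials are standard, so at most $h(u-t)$ elements of $\mathcal B$ are divisible by $x_i^t$. Thus $P_i\leq P$. Moreover $\sum_iP_i=uh(u)-P=(k+o(1))P$. By \eqref{eq-reduced},
\begin{equation}\label{eq-det-upper}
|\Theta|\ll_u\prod_i\beta_i^{-P_i}\leq(\beta_1\cdots\beta_k)^{-(1-o(1))P}\leq m^{-(4n+\eps-o(1))P}.
\end{equation}

\emph{The lower bound.} The number $\Theta$ is integral at all primes not dividing $m$. Let $l\mid m$. The coordinates $x_i$ and the matrix entries $y_{ij}$ on $\cO_l=M_n(\Z_l)$ generate the same $\Z_l$-algebra. Introduce a homogenising variable $y_0$, and let $I\subset\Z_l[y_0,y_{ij}]$ be the homogeneous ideal of all forms vanishing on $\mathcal Y$. Each graded piece of the quotient is free, so the reduction $\bar I$ modulo $l$ has Hilbert function $h$. We use the lexicographic order with
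\[
y_{1n}>\dots>y_{11}>y_{2n}>\dots>y_{n1}>y_0,
\]
for which the leading term of any minor is its antidiagonal. Let $\mathcal B_l$ be the set of standard monomials $y_0^{a_0}y^a$ of degree $u$ for $\bar I$.

Consider the multiset containing each cell $(i,j)$ exactly $a_{ij}$ times. Order it coordinatewise, with the copies of one cell ordered linearly. Its longest chain has $\Pi(a)$ elements, so it splits into $\Pi(a)$ antichains. Each antichain is the antidiagonal of a minor. Hence $\pm y_0^{a_0}y^a$ is the leading term of a form $F_a$ that equals $y_0^{a_0}$ times a product of $\Pi(a)$ minors.

By triangularity and Nakayama's lemma, the $F_a$ attached to $\mathcal B_l$ are a basis of the degree $u$ part of $\Z_l[y_0,y_{ij}]/I$. So $\Theta$ is a $\Z_l$-multiple of $\det(F_a(\gamma_j))$, where we set $y_0=1$. Lemma \ref{lem-den}(a) gives
\[
v_l(\Theta)\geq-v_l(m)\sum_{\mathcal B_l}\Pi(a).
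\]

Only finitely many monomial ideals have a given Hilbert function \cite{Mac}. For each of those with Hilbert function $h$, the exponents of the standard monomials form a finite disjoint union of translated coordinate orthants of dimension at most $k+1$. As $u\to\infty$, the distribution of $(a_0,a)/u$ over $\mathcal B_l$ therefore tends to an average of uniform distributions on $k$-dimensional faces of the standard simplex.

A uniform point of such a face is a vector of $k+1$ independent exponential variables divided by their sum. This sum has mean $k+1$ and is independent of the quotient. Since $\Pi$ is continuous, homogeneous and monotone, \eqref{eq-lpp} shows that its mean on the face is at most $4n/(k+1)$. Thus $\sum_{\mathcal B_l}\Pi(a)\leq(4n+o(1))P$, uniformly in $l$, and
\[
|\Theta|\geq m^{-(4n+o(1))P}.
\]
For a large fixed $u$ and large $m$, this contradicts \eqref{eq-det-upper}. The claim follows.
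\end{proof}

\subsection{Nearly invariant subspaces}

For subspaces $X,U\subset A$, let $XU$ be the span of all products. Orthogonal complements refer to the form $\tr(xy)$. The next lemma is a linear version of Olson's inequality. We include the standard isoperimetric proof.

\begin{lemma}\label{lem-olson}
Suppose that $X$ contains $1$ and generates the algebra $A$. If $U\neq0$ and $XU\neq A$, then $\dim XU\geq\dim U+\frac12\dim X$.
\end{lemma}

\begin{proof}
Let $c$ be the minimum of $\dim XU-\dim U$ over all such $U$, and call $U$ extremal if it attains this minimum. The space $U^*=(XU)^\perp$ satisfies $U^*X\subset U^\perp$. By symmetry, the analogous minimum for right multiplication by $X$ is also $c$, and $U^*$ attains it whenever $U$ is extremal.

Choose an extremal space $B$ of least dimension, taking both sides into account. Passing to the opposite algebra if necessary, we may assume that $\dim XB=\dim B+c$. After a right translation, $1\in B$. From $\dim B\leq\dim B^*$ we get $2\dim B+c\leq n^2$.

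Let $0\neq b\in B$, and put $B_1=B\cap Bb\neq0$ and $B_2=B+Bb$. Then
\[
\dim XB_1+\dim XB_2\leq\dim XB+\dim XBb=\dim B_1+\dim B_2+2c.
\]
Since $\dim XB_1\geq\dim B_1+c$, we obtain $\dim XB_2\leq\dim B_2+c<n^2$. Hence $\dim XB_2\geq\dim B_2+c$, and so $B_1$ is extremal. By minimality $Bb=B$.

Thus $B$ is a proper subalgebra, and in particular a division ring. The right $B$-vector space $XB$ strictly contains $B$, because $X$ generates $A$. It follows that $\dim XB\geq2\dim B$, whence $c\geq\frac12\dim XB\geq\frac12\dim X$.
\end{proof}

Put $s=1$ for $n\leq4$ and $s=e/4$ for $n\geq5$, and define
\[
s_i=\min(i,n^2-i,s),\qquad r_W(\gamma)=\dim(W+\gamma W)-\dim W.
\]

\begin{lemma}\label{lem-invariant}
Let $W\subset A$ be a subspace of dimension $i$, where $0<i<n^2$. Then the set $\mathcal G(W)=\{\gamma\in A^\times:r_W(\gamma)<s_i\}$ is thin or lies in a proper subalgebra.
\end{lemma}

\begin{proof}
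For $n\leq4$, the set lies in the proper subalgebra $\{x:xW\subset W\}$. Let $n\geq5$. For $\gamma\in\mathcal G(W)$ put $r=r_W(\gamma)$ and
\[
U=W\cap\gamma^{-1}W,\qquad U'=W+\gamma W,\qquad X=\{x\in A:xU\subset U'\}.
\]
Then $\dim U=i-r>0$, $\dim U'=i+r<n^2$ and $1\in X$. The $(r+1)$-minors of the map $x\colon W\to A/W$ define a scheme of bounded degree, and $X$ is its Zariski tangent space at $\gamma$. If $\dim X<e$ for every $\gamma$, then $\mathcal G(W)$ is thin.

Suppose that $\dim X\geq e$ for some $\gamma$. Then
\begin{equation}\label{eq-growth}
\dim XU-\dim U\leq2r<\tfrac12\dim X.
\end{equation}
By Lemma \ref{lem-olson}, $X$ generates a proper subalgebra $B$. The index $n^2/\dim B$ is an integer dividing $n^2$, and it is at most $n^2/e<2n/(n-2)$. So $n\geq6$, $\dim B=n^2/2$ and $\dim X>n^2/3$.

Choose $0\neq y\in U'^\perp$. Define $\pi\colon A\to\operatorname{Hom}_\Q(B,\Q)$ by $\pi(u)(b)=\tr(buy)$. This is a surjection of left $B$-vector spaces, so its kernel is a line $Bu_0$. The space $\pi(U)$ annihilates $X$, and hence
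\[
\dim\pi(U)\leq n^2/2-\dim X<\tfrac12\dim X.
\]
If $\pi(U)\neq0$, then $\pi(XU)=X\pi(U)$ has dimension at least $\dim X$. This contradicts \eqref{eq-growth}, since $XU/U$ surjects onto $\pi(XU)/\pi(U)$. Therefore $U\subset Bu_0$.

Finally let $\gamma'\in\mathcal G(W)$ be arbitrary, with $r'=r_W(\gamma')$. Both $U$ and $\gamma'U$ lie in $W+\gamma'W$. Since $i+r\geq\dim XU\geq e$, we get
\[
\dim(U\cap\gamma'U)\geq i-2r-r'\geq e-3r-r'>0.
\]
So $\gamma'$ maps a non-zero element of $Bu_0$ into $Bu_0$, which means that $\gamma'\in B$.
\end{proof}

\begin{lemma}\label{lem-subalgebra}
For each proper subalgebra $B\subset A$ there is a positive integer $\Delta_B\ll D^{O(1)}$, independent of $m$ and $m'$, such that $\#(B\cap\cS)\ll m^{n-2+\eps}$ whenever $m\leq D$ and $(mm',\Delta_B)=1$.
\end{lemma}

\begin{proof}
Consider the equations $x\cdot m\gamma=m\gamma\cdot x$ for all $\gamma\in B\cap A(m',m)$ and all $m,m'$ in the given range. In the basis $b_i$ they have integer coefficients of size $O(D^{O(1)})$. By the double centraliser theorem they have a solution outside $\Q$. By Cramer's rule they have a solution $\iota\in\cO\setminus\Q$ with $\|\iota\|_z\ll D^{O(1)}$. Let $\Delta_B$ be $D$ times the absolute discriminant of the minimal polynomial of $\iota$.

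For $l\nmid\Delta_B$, the ring $\Z_l[\iota]$ is a product of unramified discrete valuation rings. Every $\iota$-stable lattice in $\Q_l^n$ is free over it, of rank $n/[\Q(\iota):\Q]\leq n/2$. By the Hermite normal form, such a lattice has at most $(j+1)^nl^{j(n/2-1)}$ stable sublattices of index $l^j$. The same holds for superlattices.

For $\gamma\in B\cap\cS$, the lattices $\Lambda_l\cap\gamma\Lambda_l$ and $\gamma\Lambda_l$ are stable. So there are $O((mm')^{n/2-1+\eps})$ possibilities for the family $(\gamma\Lambda_l)_l$. This family determines $\gamma$ up to a unit $\xi\in\cO^\times$ with $\|\xi\|_z\ll1$, and there are $O(1)$ such units.
\end{proof}

We now combine the two cases.

\begin{proposition}\label{prop-disc}
There is a positive multiple $\Delta\ll D^{O(1)}$ of $D$, depending on $z$, such that
\[
\#A(m',m)\ll m^{n-2+\eps}
\]
whenever $m\leq D^{1/(32n)-\eps}$, $m/2\leq m'\leq2m$ and $(mm',\Delta)=1$.
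\end{proposition}

\begin{proof}
For $0<i<n^2$, let $W_i$ be the span of $b_1,\dots,b_i$ and put $t_i=\log(\beta_{i+1}/\beta_i)\geq0$. Let $\Delta$ be the product of $D$ and the numbers $\Delta_B$, for the subalgebras that Lemma \ref{lem-invariant} attaches to the $W_i$. We may assume that $m$ is large.

Let $\gamma\in\cS$. From the vectors $b_j$ and $\gamma b_j$, select a basis of $A$ adapted to the flag $W_i+\gamma W_i$. Exactly $n^2-i-r_{W_i}(\gamma)$ of the selected vectors have index $j>i$. They all lie in $\cO+\gamma\cO$, which has covolume $D^{1/2}m^{-n}$ by Lemma \ref{lem-den}(b). Hadamard's inequality and \eqref{eq-reduced} give
\begin{equation}\label{eq-flag}
\sum_ir_{W_i}(\gamma)\,t_i\leq n\log m+O(1).
\end{equation}

Next, we have
\[
n^2-i\leq\frac{n^2}e\max(0,e-i)+\frac{n^2-e}s\,s_i .
\]
For $i\leq e$ this amounts to $s_i\geq is/e$, and for $i\geq e$ it follows from $s\leq n^2-e$. Multiplying by $t_i$ and summing, we get
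\[
\frac12\log D\leq\frac{n^2}e\log(\beta_1\cdots\beta_e)+\frac{n^2-e}s\sum_is_it_i+O(1).
\]
The constant
\[
\kappa_n=\frac{n^2}e\min(e,4n)+\frac{n^2-e}s\,n
\]
is at most $16n$. Indeed, $\kappa_3=30$ and $\kappa_4=60$, while for $n\geq5$ we have
\[
\frac{\kappa_n}n\leq\min\Bigl(n,\frac{8n}{n-2}\Bigr)+\frac{8n}{n-2}-4\leq16.
\]
So our assumption on $m$ implies that, for some $\eps'>0$ depending on $n$ and $\eps$,
\[
\beta_1\cdots\beta_e\geq m^{\min(e,4n)+\eps'}\qquad\text{or}\qquad\sum_is_it_i\geq(n+\eps')\log m.
\]
In the first case $\cS$ is thin by Lemma \ref{lem-det}. In the second case \eqref{eq-flag} shows that $\cS\subset\bigcup_i\mathcal G(W_i)$. The result follows from \eqref{eq-thin} and Lemmas \ref{lem-invariant} and \ref{lem-subalgebra}.
\end{proof}

\section{Counting in the spectral aspect}\label{sec-spec}

In this section $n\geq3$ is prime and $\tau\geq2$. We choose
\begin{equation}\label{eq-length}
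L=\bigl(\tau^{N/2}\min(D^{1/2},\tau^{N/18})\bigr)^{1/(2n-1)}
\end{equation}
and put
\[
M=L^2,\qquad\eta=M^{-2/n},\qquad\rho=\tau^{-n/(2n+4)},\qquad Z=\tau^{(n-1)/2}.
\]
Here $\eta$ is the spacing of the elements in $\Sigma_2$, and $\rho$ is chosen so that $\rho^d=\tau^{-N/2}$. We have $Z^{n/(2n-1)}\leq M\leq Z^{10n/(9(2n-1))}$. Comparing exponents gives
\begin{gather}
\tau^{-1}\leq\eta\leq\rho\leq L^{-2/n},\qquad\tau^{1/2}\leq M\leq Z^{2/3},\label{eq-sizes}\\
(\tau\eta)^{(n-1)/2}\geq M^{3/4},\qquad(\rho/\eta)^2\leq(\tau\rho)^{1/2}.\label{eq-sizes2}
\end{gather}
The last two inequalities reduce to $10(7n-4)\leq36(2n-1)$ and $10n^2-53n+124\geq0$.

We cover $\Omega$ by $O(\tau^\eps)$ \emph{boxes}. A box consists of the $k_1e^Hk_2$ with
\[
g_i\leq H_i-H_{i+1}+\tau^{-1}<2g_i\qquad(1\leq i<n),
\]
where $\tau^{-1}\leq g_i\ll1$. Fix a box, and let $g_\alpha$ be the largest $g_i$ among the indices crossed by $\alpha$. On the box we have $w\asymp w_0$, where
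\[
w_0=\prod_\alpha(\tau g_\alpha)^{-1/2}.
\]
Haar measure in Cartan coordinates is $\prod_\alpha\sinh\alpha(H)\,dk_1\,dH\,dk_2$, and $H$ is a Lipschitz function on $G$. So for $\tau^{-1}\leq\sigma\leq1$, the $O(\sigma)$-neighbourhood of the box has volume $O(\sigma^d\cN(\sigma))$, where
\[
\cN(\sigma)=\prod_\alpha\max(1,g_\alpha/\sigma)\prod_i\max(1,g_i/\sigma).
\]
We say that $\gamma$ lies in the box if $\gamma_z$ does.

\subsection{Counting by spacing}

\begin{lemma}\label{lem-spacing}
Let $\delta=\max_ig_i$.
\begin{enumerate}
\item[(a)] The box contains $O(L^{n-1+2/n}\cN(L^{-2/n}))$ elements of $\bigcup_{l,l'\in\cP}A(l,l')$.
\item[(b)] The box contains $O(M^{n-1}\cN(\eta))$ elements of $\bigcup_{m\leq4M}A(m,m)$.
\item[(c)] If $\delta\leq\eta$, then the number in \textup{(b)} is $O(M^{n-1}(\delta/\eta)^{n/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (b), the points $\gamma_z\in G$ are $\gg\eta$ apart by Lemma \ref{lem-den}(c). Since $\dim G=d+N$, comparing volumes gives $O(\eta^{-N}\cN(\eta))$, and $\eta^{-N}=M^{n-1}$. For (a), apply the same argument to the matrices $z^{-1}\gamma z$ in $M_n(\R)$, which has one more dimension. They have determinant $\asymp1$ and are $\gg L^{-2/n}$ apart.

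In (c), write two of the points as $g=k+O(\delta)$ and $g'=k'+O(\delta)$ with $k,k'\in K$. As $n$ is odd, $k-k'$ is singular. So $g-g'$ has a singular value $O(\delta)$, and
\[
M^{-2}\ll|\det(g-g')|\ll\delta\,\|g-g'\|^{n-1}.
\]
The points are thus $\gg\sigma$ apart, where $\sigma=(M^2\delta)^{-1/(n-1)}$. We have $\delta\leq\sigma\leq1$ by \eqref{eq-sizes}. Since the points lie within $O(\sigma)$ of $K$, there are $O(\sigma^{-N})=O((M^2\delta)^{n/2})$ of them.
\end{proof}

\subsection{Counting by the spectral gap}

\begin{lemma}\label{lem-mixing}
For all $l,l'\in\cP$, equal or not,
\[
\sum_{\gamma\text{ in the box}}\omega_{l,l'}(\gamma)\ll\frac{M^{n-1}}{V\tau^{N/2}}\,\cN(\rho)+M^{3\theta/2}\cN(\rho)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $b$ and $\chi$ be the indicator functions of the $\rho$-neighbourhoods in $\h^n$ of the origin and of the box. We view them as bi-$K$-invariant functions on $G$. Their integrals satisfy $\int b\asymp\rho^d$ and $\int\chi\ll\rho^d\cN(\rho)$. Moreover $\chi*b\geq0$, and $\chi*b=\int b$ on the box.

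Translate $b$ and $\chi$ by $z$ and sum over $\cO^1$. This gives functions $b_z$ and $\chi_z$ on the component $\cO^1\backslash\h^n$ of $X_\cO$, which we extend by zero. At each point only $O(1)$ terms of these sums are non-zero, so $\|b_z\|_2^2\ll\int b$ and $\|\chi_z\|_2^2\ll\int\chi$. By unfolding, the sum in the lemma is
\[
\ll\rho^{-d}\langle Y_lY_{l'}b_z,\chi_z\rangle .
\]

The operator $Y_lY_{l'}$ acts on locally constant functions by a scalar of size $O(M^{n-1})$. The locally constant part of $b_z$ therefore contributes $O(\rho^{-d}M^{n-1}V^{-1}\int b\int\chi)$. This is the first term.

For a Hecke--Maa{\ss} form $\psi$ in the orthogonal complement, \eqref{eq-hecke} and \eqref{eq-gap} give
\[
|Y_l(\psi)Y_{l'}(\psi)|^2\ll L^{6\theta}(1+|T_l(\psi)|^2).
\]
By Cauchy--Schwarz, the remaining contribution is
\[
\ll\rho^{-d}M^{3\theta/2}\bigl(\|b_z\|_2+\|T_lb_z\|_2\bigr)\|\chi_z\|_2 .
\]
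The elements of $A(l,l)$ are $\gg L^{-2/n}$ apart, and $L^{-2/n}\geq\rho$. So only $O(L^{2N/n})=O(L^{n-1})$ of them have $\gamma_z$ within $O(\rho)$ of $K$. Unfolding again and using \eqref{eq-hecke}, we find that $\|T_lb_z\|_2^2\ll\int b$. This gives the second term.
\end{proof}

\subsection{Summing over the boxes}

\begin{proposition}\label{prop-spec}
For $L$ as in \eqref{eq-length}, we have $\Sigma_1+\Sigma_2\ll L(\tau D)^\eps$.
\end{proposition}

\begin{proof}
It suffices to show that each box contributes $O(LD^\eps)$. For $\sigma>\rho$, apply \eqref{eq-cross} to the indices with $g_i>\sigma$, and integrate against $d\sigma/\sigma$. This gives $\cN(\rho)\leq\prod_\alpha\max(1,g_\alpha/\rho)^{1+2/n}$. Since $\rho^{-1-2/n}=\tau^{1/2}$, each factor is $O((\tau g_\alpha)^{1/2})$. Thus
\begin{equation}\label{eq-mass}
w_0\,\cN(\rho)\ll1.
\end{equation}
As $\cN(L^{-2/n})\leq\cN(\rho)$, Lemma \ref{lem-spacing}(a) shows that the box contributes $O(L^{2/n})$ to $\Sigma_1$.

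Write $\Sigma_2=\Sigma^{\neq}+\Sigma^{=}$, according to whether $l\neq l'$ or $l=l'$. These sums involve $O(M)$ and $O(L)$ pairs, respectively. By Lemma \ref{lem-mixing}, \eqref{eq-mass}, \eqref{eq-length} and \eqref{eq-volume}, each pair contributes
\[
\ll M^{-1/2}D^\eps+M^{3\theta/2}\bigl(w_0^2\cN(\rho)\bigr)^{1/2}.
\]
This is sufficient
\begin{equation}\label{eq-criteria}
\text{for }\Sigma^{\neq}\text{ if }w_0^2\cN(\rho)\ll M^{-1-3\theta},\qquad\text{for }\Sigma^{=}\text{ if }w_0^2\cN(\rho)\ll M^{-3/2}.
\end{equation}
Let $J$ be the number of indices with $g_i>\rho$, and let $R$ be the number of roots with $g_\alpha>\rho$. Then
\begin{equation}\label{eq-square}
w_0^2\cN(\rho)\ll(\tau\rho)^{-R}\rho^{-J}=Z^{-\xi},\qquad\xi=\frac{(n+4)R-nJ}{(n+2)(n-1)}.
\end{equation}
There are three cases.

\emph{Case 1: $R>n-1$.} If $n=3$, then $(J,R)=(2,3)$ and $\xi=3/2$. By \eqref{eq-sizes} we get $Z^{-\xi}\leq M^{-9/4}$, while $1+3\theta=11/5$.

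Let $n\geq5$. If $J=1$, then $R\geq2n-4$, and the numerator of $\xi$ is at least $2n^2+3n-16$. If $J\geq2$, we insert the first bound of \eqref{eq-cross}. The result is concave in $J$, with values $2n^2+3n-12$ at $J=2$ and $N(n+2)$ at $J=n-1$. In all cases $\xi\geq7/4$. So $Z^{-\xi}\leq M^{-21/8}$, while $1+3\theta<5/2$.

Thus both conditions in \eqref{eq-criteria} hold for every $n$.

\emph{The sum $\Sigma^{\neq}$ in the remaining cases.} By Lemmas \ref{lem-kernel} and \ref{lem-spacing}(b), the box contributes $O(w_0\cN(\eta))$ to $\Sigma^{\neq}$. Attach the factor of $\cN(\eta)$ with index $i$ to the $i$-th simple root. By \eqref{eq-sizes2}, a root with $g_\alpha\leq\rho$ then contributes at most
\[
(\tau g_\alpha)^{-1/2}\max(1,g_\alpha/\eta)^2\leq1.
\]
Hence $w_0\cN(\eta)\leq1$ if $R=0$. If $R=n-1$, then $J=1$, and with $\delta=\max_ig_i$ we obtain
\[
w_0\cN(\eta)\leq(\tau\delta)^{-(n-1)/2}(\delta/\eta)^n\ll M^2/Z\leq L.
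\]
It remains to treat $\Sigma^{=}$ when $R=n-1$ or $R=0$.

\emph{Case 2: $R=n-1$.} Here $\xi=(n^2+2n-4)/(n^2+n-2)\geq1$. So $Z^{-\xi}\leq M^{-3/2}$, as required in \eqref{eq-criteria}.

\emph{Case 3: $R=0$.} Now $\cN(\rho)=1$ and $w_0\leq(\tau\delta)^{-(n-1)/2}$. If $\delta\geq\eta$, then \eqref{eq-sizes2} gives $w_0^2\leq M^{-3/2}$, and \eqref{eq-criteria} applies.

If $\delta<\eta$, we use Lemma \ref{lem-kernel}. Elements of denominator $1$ contribute $O(L)$. Those of denominator $l$ are covered by our bound for $\Sigma_1$. By Lemma \ref{lem-spacing}(c) and \eqref{eq-sizes2}, those of denominator $l^2$ contribute in total
\[
\ll M^{2-n}(\tau\delta)^{-(n-1)/2}M^{n-1}(\delta/\eta)^{n/2}\leq M(\tau\eta)^{-(n-1)/2}\leq M^{1/4}.
\]
This completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-vol}}

Let $\cP$ be the set of primes in $[L,2L]$ not dividing the integer $\Delta$ of Proposition \ref{prop-disc}. Only $O(\log 3D)$ primes are excluded. So $|\cP|\gg L/\log 2L$ unless $L\ll(\log3D)^2$, and in that case we can use \eqref{eq-baseline}. By \eqref{eq-pretrace} we always have
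\begin{equation}\label{eq-final}
|\phi(z)|^2\ll(LD)^\eps\,S\,L^{-2}(L+\Sigma_1+\Sigma_2).
\end{equation}

\subsection{The discriminant aspect}

Let $n\geq3$ be arbitrary. By \eqref{eq-baseline} we may assume that $D$ is large. Choose $L$ with $4L^2=D^{1/(32n)-\eps}$. We use $w\leq1$, Lemma \ref{lem-kernel} and Proposition \ref{prop-disc} to get
\[
\Sigma_1\ll L^{1-n}\cdot L^2\cdot L^{n-2+\eps},\qquad
\Sigma_2\ll L^2\cdot L^{2-2n}L^{2n-4+\eps}+L\bigl(1+L^{4-2n}L^{2n-4+\eps}\bigr).
\]
Both are $O(L^{1+\eps})$. Hence $|\phi(z)|^2\ll SD^{-1/(64n)+\eps}$. Since $S\ll\lambda^{n(n-1)/4}$, Theorem \ref{thm-vol} follows from \eqref{eq-volume}.

\subsection{The spectral aspect}

Let $n=p$ be prime. Proposition \ref{prop-spec} and \eqref{eq-final} give
\[
|\phi(z)|^2\ll(TV)^\eps\,S\,\bigl(\tau^{N/2}\min(V,\tau^{N/18})\bigr)^{-1/(2p-1)}.
\]
For $\tau<2$ this follows from \eqref{eq-baseline}. We have $S=T^N(\tau/T)^{p/2}$ and $p/2>5N/(9(2p-1))$. So for fixed $T$ the right side increases with $\tau$, and we may replace $\tau$ by $T$ and $S$ by $T^N$. With $\lambda_0=\lambda^{p(p-1)/8}\gg T^{N/2}$, we arrive at
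\begin{equation}\label{eq-spec-final}
\|\phi\|_\infty\ll(\lambda V)^\eps\,\lambda_0\,\bigl(\lambda_0\min(V,\lambda_0^{1/9})\bigr)^{-1/(4p-2)}.
\end{equation}

\subsection{The hybrid bound}

Note that $\lambda_0^{1/(4p-2)}=\lambda^{\delta_1}$. If $V\leq\lambda_0^{1/9}=\lambda^{p(p-1)/72}$, then \eqref{eq-spec-final} is the bound \eqref{eq-main} with $\delta_2=1/(4p-2)$.

Otherwise \eqref{eq-spec-final} reads $\|\phi\|_\infty\ll(\lambda V)^\eps\lambda_0\lambda^{-10\delta_1/9}$. We raise this to the power $9/10$ and multiply by the bound of Theorem \ref{thm-vol} raised to the power $1/10$. The result is
\[
\|\phi\|_\infty\ll(\lambda V)^\eps\,\lambda_0\,\lambda^{-\delta_1}V^{-1/(640p)}.
\]
This proves Theorem \ref{thm-main}.

\section{Remarks on the remaining cases}\label{sec-remarks}

If Hecke points were perfectly equidistributed, the terms of $\Sigma_2$ with $l\neq l'$ would have total size about $L^{2n}/(V\tau^{N/2})$. This equals $L$ when $L^{2n-1}=V\tau^{N/2}$. Heuristically, the exponents
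\[
\delta_1=\frac{n(n-1)}{16(2n-1)},\qquad\delta_2=\frac1{4n-2}
\]
are thus the limit of this amplifier as long as the geometric side is estimated in absolute value. Theorem \ref{thm-main} attains both for prime degree and $V\leq\lambda^{p(p-1)/72}$. For larger $V$ it attains the first, and the second up to an absolute constant factor.

To remove this factor, one would have to count elements of norm $1$ with denominators as large as $V^{2/(2n-1)}$, with an error smaller than the one the Ramanujan conjecture provides. Proposition \ref{prop-disc} does so only up to $V^{1/(16n)}$.

In composite degree, Section \ref{sec-spec} meets two obstacles. The residual spectrum violates \eqref{eq-gap}, and the proof of Lemma \ref{lem-spacing}(c) fails when $n$ is even.

\end{document}
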